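\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\Gm}{\mathbf G_m}

\begin{document}

\title[Strong resolution in large characteristic]{Specialization of monomial valuations and strong resolution of singularities in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a variety of dimension $d$ over an infinite perfect field of characteristic $p$. We prove that if $p$ exceeds an explicit bound depending only on $d$, then $Y$ has a projective resolution of singularities which is an isomorphism over the smooth locus, and in which the inverse image of the singular locus is a simple normal crossings divisor.

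This is deduced from a functorial algorithm for principalization and embedded resolution by weighted blow ups, valid over every perfect field whose characteristic is large compared with the ambient dimension.

The center of each blow up is the monomial valuation which minimizes a certain norm. The main point is that a monomial valuation of the completion at a general point either is monomial at a given special point, or is bounded above there by a monomial valuation of strictly smaller norm.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a variety of dimension $d$ over a perfect field $k$. When $k$ has characteristic zero, Hironaka \cite{H} proved that $Y$ has a projective resolution of singularities which is an isomorphism over the smooth locus. The local form of this statement is Zariski's theorem \cite{Z}, which exhausts each valuation ring of the function field by algebraic regular local rings. Cutkosky and Ghezzi \cite{CG} study the union of the completions of these rings. Their main theorems rest on uniformization and monomialization, and are confined to characteristic zero.

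In characteristic $p>0$, resolution is known for $d\le 3$, by the work of Abhyankar \cite{Ab} and of Cossart and Piltant \cite{CP}. In higher dimension there are de Jong's alterations \cite{dJ} and Temkin's inseparable local uniformization \cite{Te}, both of which enlarge the function field. The paper \cite{KK} records local uniformization itself as open for $d>3$. A variety can be resolved when $p$ is larger than a bound which depends on the variety (see \cite[0.3.2]{AdJ}), but this says nothing about the class of all $d$-folds over a given field. A proof of resolution in all characteristics has been announced in \cite{Ti}. We have not verified it, and make no use of it.

In this paper we prove the strong form of resolution for all $p$ beyond a bound which depends only on the dimension. Set
$$P(n)=4^{(n+3)3^n}.$$

\begin{Theorem}\label{I1}
Suppose that $k$ is an infinite perfect field of characteristic $p>P(6d+5)$, and that $Y$ is a variety of dimension $d$ over $k$. Then there is a blow up $\pi:Y'\to Y$, with center supported in $\Sing Y$, such that $Y'$ is smooth and $\pi^{-1}(\Sing Y)$ is the support of a simple normal crossings divisor. In particular, $\pi$ is projective and is an isomorphism over the smooth locus of $Y$.
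\end{Theorem}

Finite ground fields are allowed if the bound is stated in terms of an ambient variety.

\begin{Theorem}\label{I2}
Suppose that $k$ is a perfect field of characteristic $p>P(3d+2)$, and that $X$ is a smooth variety of dimension at most $d$ over $k$.
\begin{enumerate}
\item If $I$ is a nonzero ideal sheaf on $X$, there is a blow up $X'\to X$, with center supported in $V(I)$, such that $X'$ is smooth and $I\cO_{X'}$ is the ideal of a divisor with simple normal crossings support.
\item Every closed subvariety $Y\subsetneq X$ has a smooth blow up with center supported in $\Sing Y$.
\end{enumerate}
\end{Theorem}

Both theorems are derived in Section \ref{S7} from the following one, which is proved in Section \ref{S6}.

\begin{Theorem}\label{I3}
Let $k$ and $X$ be as in Theorem \ref{I2}. To each nonzero ideal sheaf $I$, and to each closed subvariety $Y\subsetneq X$, there is associated a sequence of weighted blow ups $\cX_t\to\cdots\to\cX_0=X$ of smooth stacks with finite diagonalizable stabilizers, whose exceptional divisors have simple normal crossings, with the following properties.
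\begin{enumerate}
\item In the case of $I$, the centers lie over $V(I)$, and $I\cO_{\cX_t}$ is a monomial in the exceptional divisors.
\item In the case of $Y$, the centers lie over $\Sing Y$, and the strict transform of $Y$ in $\cX_t$ is smooth and transversal to the exceptional divisors.
\item Up to empty blow ups, the sequence commutes with smooth morphisms between smooth varieties of dimension at most $d$.
\end{enumerate}
\end{Theorem}

In characteristic zero, resolution by weighted blow ups is due to Abramovich, Temkin and W{\l}odarczyk \cite{ATW} and to McQuillan \cite{Mc}, and logarithmic versions are due to Quek \cite{Q} and W{\l}odarczyk \cite{W}. Among the monomial valuations $\nu$ with $\nu(I)\ge1$, one blows up the one whose weights $r_1\ge r_2\ge\cdots$ are lexicographically least. This rule fails in every positive characteristic, because the centers found at the points of a curve need not glue (Example \ref{Ex}). We keep the framework of these papers and change the rule. We minimize a norm $\sum\lambda_jr_j$, in which each $\lambda_j$ is much larger than the next, while the ratios stay small compared with $p$. The model for this is Kempf's optimal one parameter subgroup \cite{Ke}.

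The essential difficulty is that a monomial valuation at a general point has its coordinates in the completion at that point. At a special point these coordinates may have poles or inseparable coefficients, and there may be no hypersurface of maximal contact. In Theorem \ref{Main} we show that any such failure makes it possible to lower the norm at the special point. This is the main new result of the paper. The tools are collected in Section \ref{S3}. One of them, Lemma \ref{Frob}, is the usual estimate comparing Frobenius roots with log discrepancies (cf.\ \cite{BMS}). The size of $p$ enters the proof only to ensure that the roots of one polynomial of bounded degree generate an extension of degree prime to $p$.

In Section \ref{S5} we deduce that the minimizing valuation is unique and algebraic, and that its norm is semicontinuous. We then show that the norm strictly increases under blowing up, using the degeneration to the weighted normal cone as in \cite{W}. The passage from stacks to varieties is by Bergh's destackification theorem \cite{B}, as in \cite{ATW}.

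We have made no attempt to optimize $P(n)$. We prove nothing for smaller $p$, and we do not claim that the morphisms of Theorems \ref{I1} and \ref{I2} factor into ordinary blow ups of smooth centers.

\section{Notations}\label{S2}

A variety is an integral separated scheme of finite type over a field. In Sections \ref{S2}--\ref{S5} we fix an integer $n\ge1$ and an algebraically closed field $k$ of characteristic $p>P(n)$. The letter $q$ always denotes a power of $p$, and $X$ denotes a smooth scheme of finite type of dimension at most $n$. It is equipped with a \emph{boundary}, that is, a finite ordered set of smooth divisors whose sum has simple normal crossings. Ideal sheaves are nonzero on every component.

\emph{Coordinates} at a closed point $\xi$ are a regular system of parameters $y=(z,x)$ of $\hat\cO_{X,\xi}$ in which the $x_i$ are local equations of the boundary divisors through $\xi$. The $z_j$ are called \emph{free}. The coordinates are \emph{algebraic} if they lie in the Henselization of $\cO_{X,\xi}$. A \emph{center} at $\xi$ is a valuation of the form
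$$\nu\Big(\sum c_\alpha y^\alpha\Big)=\min\{w\cdot\alpha\mid c_\alpha\ne0\},$$
where $y$ are coordinates and the weights $w_i$ are nonnegative rational numbers. We list the weights of the free coordinates as $r_1\ge r_2\ge\cdots$, and those of the boundary coordinates as $u_1\ge u_2\ge\cdots$. Both lists are padded with zeros. They depend only on $\nu$, by part (1) of the following lemma.

\begin{Lemma}\label{Coord}
Let $\nu$ be a center with coordinates $y$ and weights $w$.
\begin{enumerate}
\item If $j$ of the free members of some system of coordinates have value at least $b$, then $r_j\ge b$.
\item If $y'$ are coordinates with $\nu(y_i')\ge w_i$ for all $i$, then $\nu$ is the center with coordinates $y'$ and weights $w$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In (1), the linear parts modulo $x$ of these $j$ elements are independent, and involve only free coordinates of weight at least $b$. In (2), the automorphism $y\mapsto y'$ maps each ideal $\{\nu\ge c\}$ into itself. Since the ring is Noetherian, it maps this ideal onto itself.
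\end{proof}

Set $\Lambda_i=4^{(n+3)3^{n+1-i}}$ for $1\le i\le n+1$. Choose real numbers $\lambda_1,\dots,\lambda_n$ and $\kappa_1>\cdots>\kappa_n>0$, linearly independent over $\mathbf Q$, with $\Lambda_i\le\lambda_i\le2\Lambda_i$ and $\sum\kappa_i\le1$. For $i\le n$ set $L_i=\sum_{j>i}\lambda_j$ and $C_i=64\Lambda_{i+1}$. We have $\Lambda_1=P(n)$, $\Lambda_i=\Lambda_{i+1}^3$ and $L_i\le3\Lambda_{i+1}$, so that
\begin{equation}\label{const}
32n\le C_i<p,\qquad 17L_i\le C_i,\qquad C_i(L_i+4^n)\le\lambda_i .
\end{equation}
The \emph{norm} of a center, or of a weight vector, is
$$\|\nu\|=\sum\lambda_jr_j+\sum\kappa_ju_j .$$
It is a maximum of linear forms in the weights. Thus it is convex, and it is strictly increasing in each weight. The norm of a center determines the lists $(r_j)$ and $(u_j)$.

A center is \emph{admissible} for an ideal $I$ if $\nu(I)\ge1$. The Newton polyhedron $\Delta$ of $I$ in coordinates $y$ is the convex hull of the sets $\alpha+\mathbf R_{\ge0}^{\dim X}$, for the monomials $y^\alpha$ which occur in elements of $I$. If $\xi\in V(I)$, we let $\ell(\Delta)$ be the minimum of $\|w\|$ over the real vectors $w\ge0$ with $w\cdot\alpha\ge1$ on $\Delta$. Clearly $\Delta\subset\Delta'$ implies $\ell(\Delta)\le\ell(\Delta')$.

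\begin{Lemma}\label{LP}
The minimum $\ell(\Delta)$ is attained at a unique vector, which is rational. There is no infinite strictly increasing sequence of numbers of the form $\ell(\Delta)$.
\end{Lemma}

\begin{proof}
Fix the order of the free weights and the order of the boundary weights. We are then minimizing a linear form with $\mathbf Q$-independent positive coefficients on a rational polyhedron. It is not constant on any edge, so the minimum is attained at a single vertex. Hence the set of all minimizers is a finite set of rational points. It is convex, so it is one point.

By Maclagan's theorem \cite{Ma}, a polynomial ring has no infinite antichain of monomial ideals. It has no infinite strictly ascending chain either. So by Ramsey's theorem, every infinite sequence of monomial ideals has a weakly descending subsequence. Since there are only finitely many possibilities for the numbers of free and boundary coordinates, the second statement follows.
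\end{proof}

We will use two elementary facts. A center attains its value on $f\neq0$ at a vertex $\alpha$ of the Newton polyhedron of $f$, and then $y^{m\alpha}$ occurs in $f^m$ for every $m$. For any real $t>0$, there are ratios $q/m>t$, with $m$ a positive integer, arbitrarily close to $t$.

\section{Centers at a geometric point}\label{S3}

Let $R$ be the Henselization of $\cO_{X,\xi}$. It is the ring of algebraic power series in any algebraic coordinates $y=(z_1,\dots,z_l,x)$, and Weierstrass preparation and division hold in it \cite{La}. Set $\bar R=R/(x)$, and write $\bar f$ for the class of $f\in R$.

Suppose that $\zeta:R\to\Omega$ is a $k$-homomorphism to an algebraically closed field. It defines a closed point of $X_\Omega$. Let $A=\Omega[[y-\zeta(y)]]$ be the complete local ring of this point, so that $R\subset A$. Throughout this section and the next, $\nu$ is a center at $\zeta$, with free weights $r_1\ge r_2\ge\cdots$. An $x_i$ with $\zeta(x_i)\ne0$ is a unit of $A$, so there may be more free coordinates at $\zeta$ than at $\xi$.

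If the $z_j$ are listed by decreasing value, then
\begin{equation}\label{br}
\nu(z_j)\le r_j .
\end{equation}
Indeed, those of positive value are part of a system of free coordinates at $\zeta$, and Lemma \ref{Coord} applies.

\begin{Definition}
Set $e(\nu,z)=\sum_jr_j-\sum_{j=1}^l\nu(z_j)$. The \emph{excess} $e(\nu)$ is the minimum of $e(\nu,z)$ over all algebraic coordinates at $\xi$. A monomial valuation $\omega$ of $\bar R$, with coordinates in $\bar R$ and nonnegative rational weights, \emph{bounds} $\nu$ if $\nu(f)\le\omega(\bar f)$ for all $f\in R$.
\end{Definition}

The minimum exists since $\nu$ is discrete, and $0\le e(\nu)\le nr_1$.

Each of $R$ and $A$ is free over its subring of $q$-th powers, with basis the $y^\alpha$ for $0\le\alpha_i<q$. We write the corresponding expansion as
$$G=\sum y^\alpha G_\alpha^q .$$

\begin{Lemma}\label{Frob}
For all $G\in A$ and all $\alpha$, we have $\nu(y^\alpha G_\alpha^q)\ge\nu(G)-q\,e(\nu,z)$. If $e(\nu,z)=0$, then $\nu$ agrees on $R$ with the center at $\xi$ which has coordinates $y$ and weights $\nu(y_i)$, and this center has the same norm as $\nu$.
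\end{Lemma}

\begin{proof}
Let $t_i$ be the coordinates of $\nu$, and let $\sigma$ be the sum of all its weights. Let $\Phi:A\to A^q$ take the coefficient of $\prod t_i^{q-1}$ in the basis of monomials in $t$. Then $\nu(\Phi(G))\ge\nu(G)-(q-1)\sigma$. Since $\Phi$ generates the $A$-module $\operatorname{Hom}_{A^q}(A,A^q)$, every $A^q$-linear map $A\to A^q$ satisfies the same inequality. Now $G_\alpha^q$ is the coefficient of $\prod y_i^{q-1}$ in $G\prod y_i^{q-1-\alpha_i}$. Thus
$$\nu(y^\alpha G_\alpha^q)\ge\nu(G)-(q-1)\Big(\sigma-\sum\nu(y_i)\Big),$$
and $\sigma-\sum\nu(y_i)=e(\nu,z)$.

Suppose that $e(\nu,z)=0$. If $y^\alpha$ occurs in $f\in R$ and $q>\max\alpha_i$, then $f_\alpha$ is a unit, so $\nu(f)\le\nu(y^\alpha)$. On the other hand, $f$ lies in the ideal of $R$ generated by the monomials which occur in it. So $\nu(f)$ is the least value of these monomials. The norms agree by (\ref{br}).
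\end{proof}

\begin{Lemma}\label{Cap}
If $\omega$ bounds $\nu$, then it still does so after all of its weights which exceed $r_1$ are lowered to $r_1$.
\end{Lemma}

\begin{proof}
Lift the coordinates of $\omega$ to free coordinates $z$ of $R$. The substitution $z\mapsto z+\tau$, $x\mapsto x$ defines a map $A\to A[[\tau]]$. If the $\tau_j$ are given weight $r_1$, it does not lower the value of any coordinate of $\nu$. Thus the Hasse derivatives in $z$ satisfy $\nu(\partial^{[\beta]}f)\ge\nu(f)-r_1|\beta|$.

Suppose that $z^\alpha$ occurs in $\bar f$. Write $\alpha=\beta+\gamma$, where $\beta$ is the part on the coordinates of weight greater than $r_1$. Then $z^\gamma$ occurs in $\partial^{[\beta]}\bar f$, so $\nu(f)\le r_1|\beta|+\omega(z^\gamma)$.
\end{proof}

\begin{Lemma}\label{Order}
Let $C$ be a positive integer and let $\rho\ge0$ be rational. Suppose that $\nu(g)\le\rho\ord\bar g$ for all $g\in R$ with $\ord\bar g\le C$. Set $e=e(\nu,z)$. Then $\nu$ is bounded by the valuation which gives $z_j$ the weight $\min\{\rho+e/C,\ \nu(z_j)+e\}$.
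\end{Lemma}

\begin{proof}
Let $S$ be the set of $j$ for which the minimum is $\rho+e/C$. Let $\alpha$ be a vertex of the Newton polyhedron of $\bar f$. We may assume that $\alpha\ne0$, as otherwise $f$ is a unit. Set $a=\sum_{j\in S}\alpha_j$, and let $t$ be the largest of $a/C$ and the $\alpha_j$ with $j\notin S$.

Take $q/m>t$, and write $m\alpha=q\beta+\gamma$ with $0\le\gamma_j<q$. Then $\beta$ is supported on $S$ and $|\beta|\le C$. The monomial $z^\beta$ occurs in $g=(f^m)_\gamma$, so $\nu(g)\le\rho|\beta|$. The hypothesis also gives $\nu(z_j)\le\rho$. By Lemma \ref{Frob},
$$m\nu(f)\le\nu(z^\gamma)+q\rho|\beta|+qe\le m\rho a+m\sum_{j\notin S}\alpha_j\nu(z_j)+qe .$$
Divide by $m$, let $q/m$ tend to $t$, and use $t\le a/C+\sum_{j\notin S}\alpha_j$.
\end{proof}

\begin{Lemma}\label{Bdry}
Suppose that $\omega$ bounds $\nu$. Then there is a center $\nu_0$ at $\xi$, with algebraic coordinates, such that $\nu\le\nu_0$ on $R$, the free weights of $\nu_0$ are the weights of $\omega$, and $\nu_0(x_i)=\nu(x_i)+e(\nu)$ for all $i$.
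\end{Lemma}

\begin{proof}
Choose $z$ with $e(\nu,z)=e(\nu)=e$, and identify $\bar R$ with the ring of algebraic series in $z$. Let $\tilde z$ be the coordinates of $\omega$, and define $\nu_0$ by the stated weights on $(\tilde z,x)$. Suppose that $\nu_0(f)$ is attained at the vertex $\tilde z^\alpha x^\gamma$. If $\gamma=0$, then $\nu(f)\le\omega(\bar f)\le\nu_0(f)$.

Otherwise take $q/m>\max\gamma_i$, and expand $G=f^m$ with respect to $y=(z,x)$. Let $x^{m\gamma}H$ be the sum of those terms $y^\beta G_\beta^q$ for which the exponent of $x$ in $y^\beta$ is $m\gamma$. Then $\bar H$ is the coefficient of $x^{m\gamma}$ in $G$, viewed as a series in $x$. So $\tilde z^{m\alpha}$ occurs in $\bar H$. By Lemma \ref{Frob},
$$m\nu(f)\le m\nu(x^\gamma)+\nu(H)+qe\le m\nu(x^\gamma)+m\omega(\tilde z^\alpha)+qe .$$
Divide by $m$ and let $q/m$ tend to $\max\gamma_i\le|\gamma|$.
\end{proof}

The remaining lemmas concern polynomials in one variable $z$. Suppose that $\mu$ is a real valuation of a field, $\theta$ and $\theta'$ are elements of nonnegative value, and $r>0$. Set
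$$\mu_{\theta,r}\Big(\sum a_j(z-\theta)^j\Big)=\min_j\{\mu(a_j)+jr\},\qquad \delta(\theta,\theta')=\min\{1,\ \mu(\theta-\theta')/r\}.$$
Then $\mu_{\theta,r}$ is a valuation, and $\mu_{\theta',r}(z-\theta)=r\,\delta(\theta,\theta')$. It follows that if the coefficients of $f$ and the elements $\theta_j$ have nonnegative value, then
\begin{equation}\label{disc}
\mu_{\theta',r}(f)\ge\delta(\theta,\theta')\,\mu_{\theta,r}(f),\qquad
\mu_{\theta,r}\Big(\prod_j(z-\theta_j)\Big)=r\sum_j\delta(\theta,\theta_j).
\end{equation}

\begin{Lemma}\label{Tame}
Let $D$ be the ring of algebraic power series over $k$ in variables $y$, and let $\mu$ be a monomial valuation in $y$. Let $K$ be a Galois extension, of degree prime to $p$, of the quotient field $F$ of $D$, and extend $\mu$ to $K$. Then the $y^\alpha$ with $0\le\alpha_i<q$ are a basis of $K$ over $K^q$, and $\mu(\sum y^\alpha G_\alpha^q)=\min\mu(y^\alpha G_\alpha^q)$ for all $G_\alpha\in K$.
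\end{Lemma}

\begin{proof}
The first statement holds because $K/F$ is separable. The equality holds for $G_\alpha\in D$, since different summands have no monomial in common. It follows for $G_\alpha\in F$.

Let $\mathcal F\subset\mathcal K$ be the quotient fields of the graded rings of $\mu$ on $F$ and $K$. We have just seen that the initial forms of the $y^\alpha$ are linearly independent over $\mathcal F^q$. The degree $[\mathcal K:\mathcal F]$ is the product of the ramification index and the residue degree, so it divides $[K:F]$. Thus $\mathcal K/\mathcal F$ is separable, and the initial forms remain independent over $\mathcal K^q$. This is the assertion.
\end{proof}

\begin{Lemma}\label{Root}
Let $D$ be the ring of algebraic power series over $k$ in variables $y$, with maximal ideal $m_D$. Let $D'\supset D$ be a domain with a real valuation $\mu$ which is nonnegative on $D$. Suppose that for every $q$, the $y^\alpha$ with $0\le\alpha_i<q$ are a basis of $D'$ over its $q$-th powers, and that $\mu(G_0^q)\ge\mu(G)-qe$ for all $G\in D'$, where $e$ is a constant.

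Let $g\in D[z]$ be monic of degree $a\ge1$, with $g\equiv z^a$ modulo $m_D$. Suppose that $\theta\in D'$, $\mu(\theta)\ge0$ and $\mu_{\theta,r}(g)>(1-\eta)ar$. Then there is $c\in m_D$ with
$$\mu(\theta-c)>(1-2\eta)r-e .$$
\end{Lemma}

\begin{proof}
Write $2q-1=ma+j$ with $0\le j<a$, and set $G=z^jg^m$. Let $b\in m_D$ be the coefficient of $z^{q-1}$ in $G$. The Hasse derivative $\partial^{[q-1]}G$ is $z^q+b$. So the coefficient of $(z-\theta)^{q-1}$ in $G$ is $\theta^q+b$, and
$$\mu(\theta^q+b)\ge m\,\mu_{\theta,r}(g)-qr .$$
Set $c=-b_0\in m_D$. Then $(\theta^q+b)_0=\theta-c$, so $\mu(\theta-c)\ge(m/q)\mu_{\theta,r}(g)-r-e$. Since $m/q$ tends to $2/a$, any large $q$ will do.
\end{proof}

\section{Specialization of centers}\label{S4}

We keep the notations of Section \ref{S3}.

\begin{Theorem}\label{Main}
Suppose that $\nu$ is a center at $\zeta$. Then there is a center $\nu_0$ at $\xi$, with algebraic coordinates, such that $\nu\le\nu_0$ on $R$ and
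$$\|\nu_0\|\le\|\nu\|-e(\nu).$$
If $e(\nu)=0$, we can take $\nu_0=\nu$ on $R$.
\end{Theorem}

The proof is by induction on the number of free coordinates, and the induction shifts the coefficients of the norm. For a center or a monomial valuation with free weights $r_1\ge r_2\ge\cdots$, set $|\nu|_i=\sum_j\lambda_{i+j-1}r_j$.

\begin{Proposition}\label{Ind}
Suppose that $i\ge1$ and $\dim R\le n+1-i$. Then $\nu$ is bounded by a monomial valuation $\omega$ of $\bar R$ with $|\omega|_i\le|\nu|_i-4^ie(\nu)$.
\end{Proposition}

\begin{proof}
We use induction on $l=\dim\bar R$. Write $e=e(\nu)$ and $r=r_1$. By Lemma \ref{Frob} we may assume that $e>0$. Then $r>0$ and $i\le n$. If $l=0$, the trivial valuation of $\bar R=k$ bounds $\nu$, and $|\nu|_i\ge\lambda_n\sum r_j\ge4^ne$.

Now suppose that $l>0$. Write $C=C_i$ and $L=L_i$, and set
$$\eta=\frac{2e}{Cr}.$$
Since $e\le nr$, we have $\eta\le1/16$ by (\ref{const}).

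First suppose that $\nu(g)\le(1-\eta)r\ord\bar g$ whenever $\ord\bar g\le C$. Apply Lemma \ref{Order} with $\rho=r-2e/C$, in coordinates which attain the excess. The largest weight of the resulting $\omega$ is at most $r-e/C$. By (\ref{br}), its $j$-th weight is at most $r_j+e$. So by (\ref{const}),
$$|\omega|_i\le|\nu|_i-(\lambda_i/C-L)e\le|\nu|_i-4^ne .$$

We may therefore assume that there is $g\in R$ with
\begin{equation}\label{g}
1\le a=\ord\bar g\le C,\qquad \nu(g)>(1-\eta)ar .
\end{equation}
Make a linear change of the free coordinates so that $z_1^a$ occurs in $g$, and write $z=z_1$. Let $R'$ be the ring of algebraic series in $z_2,\dots,z_l,x$, and let $A'\subset A$ be the corresponding complete local ring at $\zeta$. By Weierstrass preparation, we may assume that $g\in R'[z]$ is monic of degree $a$, and congruent to $z^a$ modulo the maximal ideal of $R'$.

\medskip\noindent\emph{Step 1. Projection of the center.}
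Consider orders of vanishing in the ring $A/m_{A'}A=\Omega[[z-\zeta(z)]]$. The boundary coordinates at $\zeta$ vanish there, so some free coordinate of $\nu$ has order $1$. Among these choose one, $t$, of largest weight $r'$. Since $g$ has order at most $a$, some monomial which occurs in its expansion in the coordinates of $\nu$ has order at most $a$. Thus $\nu(g)\le a\max\{r',r/2\}$, and (\ref{g}) gives $r'>(1-\eta)r$.

Let $\nu^+$ be obtained from $\nu$ by raising the weight of $t$ to $r$. Then
\begin{equation}\label{plus}
(1-\eta)\nu^+\le\nu\le\nu^+ .
\end{equation}
The element $t$ is a unit times $z-h$, for some $h\in A'$. Since $r$ is the largest free weight, Lemma \ref{Coord} allows us to replace $t$ by $z-h$, and the other free coordinates of $\nu^+$ by their restrictions to $z=h$. Hence the restriction $\mu$ of $\nu^+$ to $A'$ is a center, and $\nu^+=\mu_{h,r}$ on $A'[z]$. The free weights of $\mu$ are those of $\nu$ with $r'$ omitted. Since $r-r'<\eta r$, we have
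\begin{equation}\label{base}
|\mu|_{i+1}\le|\nu|_i-\lambda_ir+L\eta r,\qquad |\mu|_{i+1}\le Lr .
\end{equation}

\medskip\noindent\emph{Step 2. The excess of the projection.}
Change the coordinates $z_2,\dots,z_l$ of $R'$ so that they attain $e(\mu)$. By Lemma \ref{Frob}, we can apply Lemma \ref{Root} with $D=R'$, $D'=A'$, $\theta=h$ and the constant $e(\mu)$. We find $c_1$ in the maximal ideal of $R'$ with
$$\nu^+(z-c_1)\ge(1-2\eta)r-e(\mu).$$
The free coordinates $z-c_1,z_2,\dots,z_l$ of $R$ therefore give $e(\nu^+)\le2e(\mu)+2\eta r$. Each of them has $\nu^+$-value at most $r$, so by (\ref{plus}) its $\nu$-value is smaller by at most $\eta r$. Hence
$$e\le2e(\mu)+(l+2)\eta r\le2e(\mu)+e/4,$$
and $e(\mu)\ge3e/8$. By induction, $\mu$ is bounded by a monomial valuation $\omega'$ of $\bar R'=R'/(x)$ with
\begin{equation}\label{gain}
|\omega'|_{i+1}\le|\mu|_{i+1}-\tfrac32\,4^ie .
\end{equation}

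\medskip\noindent\emph{Step 3. Lifting the bound.}
Let $\vartheta_1,\dots,\vartheta_a$ be the roots of $g$ in an algebraic closure of the quotient field of $A'$, and extend $\mu$ to this field. Let $\theta_1,\dots,\theta_a$ be the roots of $\bar g$ in its splitting field $K$ over the quotient field of $\bar R'$, and extend $\omega'$ to $K$. The roots are counted with multiplicity. They are integral, so they have nonnegative value.

Suppose that $0\ne f\in R'[z]$, and set $\phi=\nu^+(f)$. Form the polynomial
$$N=\prod_{j=1}^a\big(f(\vartheta_j+\tau)+\epsilon\big)\in R'[\tau,\epsilon].$$
Its reduction modulo $x$ is $\bar N=\prod(\bar f(\theta_j+\tau)+\epsilon)$. Extend $\mu$ and $\omega'$ to polynomials by giving $\tau$ the weight $r$ and $\epsilon$ the weight $\phi$. By (\ref{disc}) and (\ref{g}),
$$\mu(N)=\sum_j\min\{\mu_{\vartheta_j,r}(f),\phi\}\ge\phi\sum_j\delta(h,\vartheta_j)=\frac{\phi\,\nu^+(g)}{r}\ge(1-\eta)a\phi .$$
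Since $\omega'$ bounds $\mu$, we have $\omega'(\bar N)\ge\mu(N)$. That is,
\begin{equation}\label{avg}
\frac1a\sum_j\min\{\omega'_{\theta_j,r}(\bar f),\phi\}\ge(1-\eta)\phi .
\end{equation}

Taking $f=g$ in (\ref{avg}), we find a root $\theta$ of $\bar g$ with $\omega'_{\theta,r}(\bar g)>(1-2\eta)ar$. Since $a\le C<p$, the field $K$ is Galois of degree prime to $p$. By Lemma \ref{Tame}, we can apply Lemma \ref{Root} with $D=\bar R'$, the coordinates of $\omega'$, $D'=K$ and the constant $0$. We obtain $c$ in the maximal ideal of $\bar R'$ with $\omega'(\theta-c)>(1-4\eta)r$.

Let $\omega_0$ be the monomial valuation of $\bar R$ which extends $\omega'$ and gives $z-c$ the weight $r$. On polynomials it is $\omega'_{c,r}$. From now on $\delta$ refers to $\omega'$. By (\ref{disc}),
\begin{equation}\label{close}
\frac1a\sum_j\delta(c,\theta_j)=\frac{\omega_0(\bar g)}{ar}\ge(1-4\eta)(1-2\eta)\ge1-6\eta .
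\end{equation}
For any $f$ as above and any $j$, (\ref{disc}) also gives
$$\omega_0(\bar f)\ge\delta(c,\theta_j)\min\{\omega'_{\theta_j,r}(\bar f),\phi\}\ge\min\{\omega'_{\theta_j,r}(\bar f),\phi\}-(1-\delta(c,\theta_j))\phi .$$
Averaging over $j$, and using (\ref{avg}) and (\ref{close}), we obtain
\begin{equation}\label{lift}
\omega_0(\bar f)\ge(1-7\eta)\,\nu^+(f).
\end{equation}
By Weierstrass division, every $f\in R$ is congruent to a polynomial modulo any given power of $g$. Both $\nu^+(g)$ and $\omega_0(\bar g)$ are positive. So (\ref{lift}) holds for all $f\in R$.

\medskip\noindent\emph{Step 4. Computation of the norm.}
By (\ref{plus}) and (\ref{lift}), and since $\eta\le1/16$, the valuation $(1+16\eta)\omega_0$ bounds $\nu$. Let $\omega$ be obtained from it by Lemma \ref{Cap}. The largest weight of $\omega$ is $r$, on $z-c$. Its other weights are at most $1+16\eta$ times the corresponding weights of $\omega'$. By (\ref{base}) and (\ref{gain}),
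$$|\omega|_i\le\lambda_ir+(1+16\eta)|\omega'|_{i+1}\le|\nu|_i+17L\eta r-\tfrac32\,4^ie .$$
Finally, $17L\eta r=34Le/C\le2e\le\frac12\,4^ie$ by (\ref{const}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
The last statement is part of Lemma \ref{Frob}. In general, apply Proposition \ref{Ind} with $i=1$, and then Lemma \ref{Bdry}. The free part of the norm goes down by at least $4e(\nu)$. The boundary part goes up by at most $e(\nu)\sum\kappa_j\le e(\nu)$.
\end{proof}

\section{The optimal center}\label{S5}

Let $I$ be an ideal sheaf on $X$.

\begin{Definition}
For a closed point $\xi\in V(I)$, let $\inv_\xi(I)$ be the infimum of the norms of the admissible centers at $\xi$. An admissible center of this norm is \emph{optimal}. For $\xi\notin V(I)$, set $\inv_\xi(I)=\infty$.
\end{Definition}

Small values of $\inv$ correspond to bad singularities. If $I\subset I'$, then $\inv_\xi(I)\le\inv_\xi(I')$.

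\begin{Lemma}\label{Ultra}
Suppose that $X$ is affine. Let $(\xi_a)_{a\in S}$ be closed points of $V(I)$, and let $\Delta_a$ be the Newton polyhedron of $I$ in some coordinates at $\xi_a$. Let $\mathcal U$ be an ultrafilter on $S$, let $\Omega=k^S/\mathcal U$, and let $\zeta\in X(\Omega)$ be the point defined by the $\xi_a$. Then there is an admissible center at $\zeta$ whose norm is at most $\ell(\Delta_a)$ for $\mathcal U$-almost all $a$.
\end{Lemma}

\begin{proof}
We may assume that $X$ has an \'etale map to affine space. This gives Taylor expansions at all points, whose coefficients, for a regular function, are regular functions. Almost all $\xi_a$ lie on the same boundary divisors as $\zeta$. Taking classes in $\Omega$ coefficient by coefficient, the given coordinates define coordinates at $\zeta$.

Let $\Delta$ be the Newton polyhedron of $I$ in these coordinates. Each coefficient in the expansion of a generator of $I$ is the class of the corresponding coefficients at the $\xi_a$. So the finitely many vertices of $\Delta$ lie in $\Delta_a$ for almost all $a$. Thus $\ell(\Delta)\le\ell(\Delta_a)$ for almost all $a$, and we apply Lemma \ref{LP}.
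\end{proof}

\begin{Corollary}\label{Exist}
At each closed point $\xi\in V(I)$ there is an optimal center with algebraic coordinates.
\end{Corollary}

\begin{proof}
Apply Lemma \ref{Ultra} with all $\xi_a=\xi$, a sequence with $\ell(\Delta_a)\to\inv_\xi(I)$, and a nonprincipal ultrafilter. Then apply Theorem \ref{Main}.
\end{proof}

\begin{Lemma}\label{Hom}
Suppose that integer degrees are assigned to coordinates $y$ at $\xi$, and that $I\hat\cO_{X,\xi}$ is generated by homogeneous series. Then every optimal center $\nu$ at $\xi$ has homogeneous coordinates.
\end{Lemma}

\begin{proof}
Let $\Omega$ be an algebraic closure of $k(t)$. Let $\phi$ be the automorphism of $\Omega[[y]]$ which multiplies $y_i$ by $t^{\deg y_i}$. Then $\nu\circ\phi$ is an admissible center at the point $\xi$ of $X_\Omega$, of norm $\inv_\xi(I)$. By Theorem \ref{Main}, its excess is zero. So there are free coordinates $z_j'$ over $k$ with $\nu(\phi(z_j'))=r_j$.

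Since $t$ is transcendental, each homogeneous component of $z_j'$ has $\nu$-value at least $r_j$. By multilinearity of the Jacobian determinant, we can choose one component of each $z_j'$ so as to obtain free coordinates. Now apply Lemma \ref{Coord}.
\end{proof}

Suppose that $\nu$ is an optimal center at $\xi$, with algebraic coordinates $y$ and weights $w$. Set $\ell=\|\nu\|$. Let $D$ be the least common denominator of the $w_i$. After replacing $X$ by an \'etale neighborhood of $\xi$, we may assume that the $y_i$ define an \'etale map to affine space, that $\xi$ is their only common zero, and that the boundary is given by the $x_i$.

For $m\in\mathbf Z$, let $\cJ_m$ be the ideal generated by the monomials of weight at least $m/D$. After shrinking $X$ we have $I\subset\cJ_D$. The \emph{support} $Z$ of $\nu$ is the common zero set of the coordinates of positive weight. At each closed point of $Z$, the functions $y_i$ minus their values define an admissible center of norm $\ell$, which we also call $\nu$. Set
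$$B=\Spec\bigoplus_{m\in\mathbf Z}\cJ_ms^{-m},\qquad y_i'=s^{-Dw_i}y_i,\qquad I'=s^{-D}I\cO_B .$$
Then $B$ is smooth, with \'etale coordinates $(s,y')$, and $B\setminus V(s)=X\times\Gm$. We give $B$ the boundary defined by the $x_i'$ and $s$. The group $\Gm$ acts on $B$, with $\deg s=-1$ and $\deg y_i'=Dw_i$, and it preserves $I'$.

Let $o$ be the point $s=y'=0$. Let $\nu'$ be the center at $o$ with weight $w_i$ on $y_i'$ and weight $0$ on $s$. It is admissible for $I'$, and it restricts to $\nu$ on $\cO_{X,\xi}$. Let $B_+$ be the complement in $B$ of the support of $\nu'$.

\begin{Proposition}\label{Cone}
Suppose that $\dim X<n$. Then $\nu'$ is the only optimal center for $I'$ at $o$.
\end{Proposition}

\begin{proof}
Let $\nu_1$ be optimal. By Lemma \ref{Hom}, it has coordinates $(\tilde z',x',s)$, where $\tilde z_j'$ is homogeneous of the same degree $Dw_j$ as $z_j'$. We can write $\tilde z_j'=s^{-Dw_j}\tilde z_j$, with $\tilde z_j\in\hat\cO_{X,\xi}$ and $\nu(\tilde z_j)\ge w_j$. The Jacobian matrix of $\tilde z$ with respect to $z$ at $\xi$ is block triangular, and has the same diagonal blocks as that of $\tilde z'$ with respect to $z'$ at $o$. So $(\tilde z,x)$ are coordinates at $\xi$. By Lemma \ref{Coord}, we can use the new coordinates for $\nu$ and $\nu'$ as well. We drop the tildes.

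Let $\sigma$ and $w'$ be the weights of $\nu_1$ on $s$ and $y'$. If $y^\alpha$ occurs in an element of $I$, then $s^{D(w\cdot\alpha-1)}y'^\alpha$ occurs in an element of $I'$. Thus $\sigma D(w\cdot\alpha-1)+w'\cdot\alpha\ge1$. This says that the weight vector
$$\frac{w'+\sigma Dw}{1+\sigma D}$$
is admissible for $I$, so its norm is at least $\ell$. By convexity, $\|w'\|\ge\ell$. But $\|w'\|\le\|\nu_1\|\le\|\nu'\|=\ell$, and the first inequality is strict if $\sigma>0$. Hence $\sigma=0$, and $w'=w$ by Lemma \ref{LP}.
\end{proof}

\begin{Theorem}\label{Opt}
Suppose that $\dim X<n$, and let $\nu$, $\ell$, $Z$ be as above.
\begin{enumerate}
\item $\nu$ is the only optimal center at $\xi$.
\item For all closed points $\xi'$ near $\xi$, we have $\inv_{\xi'}(I)\ge\ell$. Equality holds if and only if $\xi'\in Z$, and then the optimal center at $\xi'$ is $\nu$.
\item Suppose that $X_1\to X$ is smooth, $\dim X_1\le n$, and $\xi_1$ is a closed point over $\xi$. Give $X_1$ the pull back of the boundary. Then the pull back of $\nu$ is the only optimal center for $I\cO_{X_1}$ at $\xi_1$.
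\item If $\dim X<n-1$, then $\inv_b(I')>\ell$ at every closed point $b\in B_+\cap V(s)$ which lies over $\xi$.
\end{enumerate}
\end{Theorem}

\begin{proof}
(1) Let $\nu_1$ be optimal at $\xi$. The curve $y'=0$ in $B$ passes through $o$, and meets $X\times\Gm$ in $\{\xi\}\times\Gm$. Let $\zeta$ be a geometric generic point of this curve, lifted to the Henselization at $o$. Then $\nu_1$ defines a center at $\zeta$, with weight $0$ on the extra free coordinate $s-\zeta(s)$. It is admissible for $I'$ and has norm $\ell$.

By Proposition \ref{Cone}, $\inv_o(I')=\ell$. So Theorem \ref{Main} shows that this center has excess zero, and agrees on $\cO_{B,o}$ with an optimal center, which must be $\nu'$. Therefore $\nu_1(y_i)=w_i$ for all $i$. Since $\nu_1$ and $\nu$ have the same lists of weights, $\nu_1=\nu$ by Lemma \ref{Coord}.

(2) We may assume that $X$ is affine. Let $S$ be the set of closed points $\xi'$ such that either $\inv_{\xi'}(I)<\ell$, or $\inv_{\xi'}(I)=\ell$ and $\xi'\notin Z$. Suppose that $\xi$ lies on an irreducible component $W$ of the closure of $S$. Choose an ultrafilter on $S\cap W$ which contains the traces of all nonempty open subsets of $W$. Apply Lemma \ref{Ultra} to the coordinates of optimal centers at these points. The point $\zeta$ is a geometric generic point of $W$, so it lifts to the Henselization at $\xi$. We obtain an admissible center $\nu_1$ at $\zeta$ with $\|\nu_1\|\le\inv_{\xi'}(I)\le\ell$ for almost all $\xi'$.

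By Theorem \ref{Main} and (1), we have $\|\nu_1\|=\ell$, and $\nu_1=\nu$ on $\cO_{X,\xi}$. The first equality shows that $\inv_{\xi'}(I)=\ell$ for almost all $\xi'$. The second shows that the coordinates of positive weight vanish at $\zeta$, so that $W\subset Z$. This contradicts the definition of $S$.

Thus $S$ misses a neighborhood of $\xi$. At the points of $Z$ in this neighborhood, $\nu$ is admissible and has norm $\ell$, so it is the optimal center.

(3) Write $\hat\cO_{X_1,\xi_1}=\hat\cO_{X,\xi}[[t_1,\dots,t_m]]$. Give the $t_j$ degree $1$, and the coordinates at $\xi$ degree $0$. By Lemma \ref{Hom}, the coordinates of an optimal center can be taken to be coordinates at $\xi$ together with $m$ elements of degree $1$. Lowering the weights of the latter to zero preserves admissibility, so these weights are zero. Now apply (1).

(4) Apply (2) to $I'$ at $o$, using Proposition \ref{Cone}. We find that $\inv(I')>\ell$ at the points of $B_+$ near $o$. The $\Gm$-orbit of $b$ lies in $B_+$ and has $o$ in its closure, and $\inv(I')$ is constant on it.
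\end{proof}

The following example, which is a well known obstacle, shows the effect of replacing the lexicographic order by a norm.

\begin{Example}\label{Ex}
Let $n\ge4$, and let $I=(z^p+xy^p)$ on $\mathbf A^3$, with empty boundary. At each point of the line $\Gamma=V(y,z)$, the optimal center has weight $1/p$ on $y$ and $z$, and weight $0$ along $\Gamma$. In contrast, an admissible center with lexicographically least weights does not contain $\Gamma$ in its support.
\end{Example}

\begin{proof}
The automorphisms $(x,y,z)\mapsto(x+a^p,y,z-ay)$ preserve $I$ and are transitive on $\Gamma$. So we may work at the origin, and by Theorem \ref{Opt} the support of the optimal center contains $\Gamma$. The form $z^p+xy^p$ in $y,z$ has no linear factor over $k((x))$. Thus its restriction to any smooth formal surface through $\Gamma$ has order $p$ along $\Gamma$. It follows that an admissible center whose support contains $\Gamma$ has $r_1\ge r_2\ge1/p$, which gives the first statement. The weights $(1/p,1/(p+1),1/(p+1))$ on $(z,y,x)$ are admissible and lexicographically smaller, which gives the second.
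\end{proof}

\section{Principalization by weighted blow ups}\label{S6}

In this section $k$ is perfect, $n=3d+2$ with $d\ge1$, and $p>P(n)$. We consider stacks $\cX=[X/T]$ of pure dimension $d'\le d$. Here $X$ is smooth of finite type, and $T$ is a split torus which acts with finite stabilizers, and freely on a dense open set. We suppose given a boundary and an ideal sheaf $I$ on $\cX$. A \emph{chart} is a smooth morphism $U\to\cX_{\bar k}$ from a scheme of dimension at most $2d'+1$.

\begin{Lemma}\label{Chart}
$\cX_{\bar k}$ is covered by charts of dimension at most $2d'$.
\end{Lemma}

\begin{proof}
Let $G\subset T$ be the stabilizer of a closed point $\xi\in X_{\bar k}$. It is linearly reductive and the action is generically free, so $G$ acts faithfully on the tangent space at $\xi$. It acts trivially on the orbit of $\xi$. So it acts faithfully on the normal space to the orbit, which has dimension $d'$. Thus $G$ embeds in $\Gm^{d'}$, and $\dim\Lie G\le d'$.

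Choose a smooth locally closed subscheme $U$ through $\xi$ whose tangent space is a complement to the image of $\Lie T$. Then $U\to\cX_{\bar k}$ is smooth near $\xi$, and $\dim U=d'+\dim\Lie G$.
\end{proof}

The fiber product of any chart with one of dimension at most $2d'$ has dimension at most $3d'+1<n$. So by Theorem \ref{Opt}(3), the function $\inv(I)$ and the optimal centers do not depend on the chart.

Suppose that $I\ne\cO_\cX$. By Theorem \ref{Opt}(2), the sets $\{\inv(I)\le c\}$ are closed. Hence $\inv(I)$ has a minimum $\ell$, attained on a closed substack $Z$. The number $\ell$ determines the weights of the optimal centers along $Z$, and so it determines their denominator $D$.

The ideals $\cJ_m$ of Section \ref{S5} are defined on \'etale neighborhoods of the points of $Z$, and we take them to be trivial off $Z$. By Theorem \ref{Opt}, their completions at every closed point of $Z$ are the valuation ideals of the unique optimal center. So they agree on overlaps, and descend to $\cX_{\bar k}$. By uniqueness they are Galois invariant, so they descend to $\cX$.

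Form $B$ and $B_+$ from the corresponding $T$-invariant ideals on $X$. The \emph{weighted blow up} of $\cX$ along this center is
$$\cX'=[B_+/(T\times\Gm)].$$
It is the stack theoretic Proj of $\bigoplus_{m\ge0}\cJ_m$ (see \cite{ATW}, \cite{W}). It is proper with finite diagonal over $\cX$, it is an isomorphism off $Z$, and its formation commutes with smooth base change. The local description in Section \ref{S5} shows that $\cX'$ is a stack of the same kind as $\cX$. It also shows that the strict transforms of the boundary divisors, followed by the exceptional divisor $V(s)$, form a boundary on $\cX'$. We have $I\cO_{\cX'}=s^DI'$.

\begin{Proposition}\label{Drop}
We have $\inv(I')>\ell$ everywhere on $\cX'$.
\end{Proposition}

\begin{proof}
Off the exceptional divisor nothing has changed. Suppose that $U$ is a chart of $\cX$ of dimension at most $2d'$. Then the scheme $B_+$ formed over $U$ is a chart of $\cX'$. Since $2d'<n-1$, Theorem \ref{Opt}(4) applies at the points of the exceptional divisor.
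\end{proof}

\begin{proof}[Proof of Theorem \ref{I3}]
(1) Start with the empty boundary, and repeat the passage from $(\cX,I)$ to $(\cX',I')$. The minimum of $\inv$ is a number of the form $\ell(\Delta)$, and it strictly increases at each step. By Lemma \ref{LP}, we reach the unit ideal after finitely many steps. At each step the center lies in the zero set of the current ideal, and only a power of the exceptional divisor is divided out. This proves (1).

(2) Let $c$ be the codimension of $Y$, and set $\ell_c=\lambda_1+\cdots+\lambda_c$. At each step we use the ideal $I$ of the strict transform $\mathcal Y$ of $Y$. On a chart, $\mathcal Y$ is reduced of pure codimension $c$, and none of its components lies in the boundary. Call a point of $\mathcal Y$ \emph{good} if $I$ is generated there by $c$ free coordinates. The good points are dense in $\mathcal Y$. By Lemma \ref{Coord}(1), $\inv(I)=\ell_c$ at a good point.

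By Theorem \ref{Opt}(2), it follows that $\inv(I)\le\ell_c$ on all of $\mathcal Y$. Suppose that equality holds at a point. The support of the optimal center there contains the nearby good points, and is contained in $\mathcal Y$. So it is equal to $\mathcal Y$. Since its norm is $\ell_c$, the center has exactly $c$ positive weights, all on free coordinates. Thus the point is good.

As long as the minimum of $\inv(I)$ is less than $\ell_c$, we blow up the corresponding center. It contains no good point, so it lies over $\Sing Y$. The ideal of the new strict transform contains $I'$, so the minimum strictly increases by Proposition \ref{Drop}. By Lemma \ref{LP}, after finitely many steps all points are good.

(3) A smooth morphism of varieties induces smooth morphisms between the successive stacks. Their invariants are compared on fiber products of the charts of Lemma \ref{Chart}, which have dimension at most $3d$. By Theorem \ref{Opt}(3), each center pulls back either to the next center upstairs or to the empty set.
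\end{proof}

\section{Resolution of varieties}\label{S7}

We use the following form of a theorem of Bergh. A \emph{stacky blow up} of a smooth stack with boundary is either the blow up of a smooth center having normal crossings with the boundary, or a root stack along a boundary divisor. The new boundary consists of the transforms of the old divisors and the exceptional divisor.

\begin{Theorem}[{\cite[Theorem 1.2]{B}}]\label{Bergh}
Suppose that $\cX$ is a smooth algebraic stack of finite type over a field, with finite inertia and diagonalizable stabilizers, equipped with a boundary. Then there is a sequence of stacky blow ups after which the coarse space is smooth, and the boundary maps onto a simple normal crossings divisor in it. The sequence is functorial for smooth stabilizer preserving morphisms.
\end{Theorem}

Suppose that the complement $U$ of the boundary is a scheme. Functoriality for $U\to\cX$ and $U\to\Spec k$ shows that the sequence is trivial over $U$.

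\begin{proof}[Proof of Theorem \ref{I2}]
Apply Theorem \ref{I3}. Then apply Theorem \ref{Bergh} to $\cX_t$ in case (1), and to the strict transform of $Y$ with its induced boundary in case (2). Let $X'$, respectively $Y'$, be the resulting smooth coarse space.

Each step is the stack theoretic Proj of a finitely generated algebra of ideals $\bigoplus\cJ_m$ on a tame stack. Let $\pi$ be the map from this stack to its coarse space. The step induces on coarse spaces the Proj of $\bigoplus\pi_*\cJ_m$, which is the blow up of $\pi_*\cJ_m$ for sufficiently divisible $m$. All centers lie over $V(I)$, respectively $\Sing Y$. A composition of such blow ups is again a blow up with center supported in this set \cite[Tag 080B]{St}. This proves (2).

In case (1), the final stack maps to the blow up of $I$, and this map factors through $X'$. So $I\cO_{X'}$ is invertible. Its zero set is the image of the boundary, which has simple normal crossings.
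\end{proof}

\begin{proof}[Proof of Theorem \ref{I1}]
We first find a smooth blow up with center supported in $\Sing Y$.

Suppose that $Y$ is projective, with smooth locus $U$. The secant variety of $Y$, together with the tangent spaces at the points of $U$, has dimension at most $2d+1$. Since $k$ is infinite, there is a linear projection $Y\to\mathbf P^{2d+1}$ which is finite, injective on geometric points, and unramified along $U$. Let $\bar Y$ be its image. Then $Y\to\bar Y$ is finite and birational, and it identifies $U$ with the smooth locus of $\bar Y$.

We have $3(2d+1)+2=6d+5$. So by Theorem \ref{I2}(2), there is an ideal $\mathfrak a$ on $\bar Y$, trivial on $U$, whose blow up $Y'$ is smooth. The blow up of $\mathfrak a\cO_Y$ is finite and birational over $Y'$, and so it is equal to $Y'$. This settles the projective case. The quasi-projective case follows by taking a projective closure.

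In general, cover $Y$ by affine open sets $Y_1,\dots,Y_m$. Suppose that we have a blow up $W\to Y$, centered in $\Sing Y$, which is smooth over $Y_1\cup\dots\cup Y_{j-1}$. The inverse image of $Y_j$ is quasi-projective, so it has a smooth blow up with center supported in its singular locus. The closure of this center is supported in $\Sing W$. Blowing it up gives a variety which is smooth over $Y_1\cup\dots\cup Y_j$. After $m$ steps we have a smooth blow up of $Y$.

Finally, apply Theorem \ref{I2}(1) to the ideal of the inverse image of $\Sing Y$.
\end{proof}

We end with two consequences. The second supplies, in large characteristic, the directed system of regular local rings from which \cite{CG} starts.

\begin{Corollary}
Suppose that $k$ is an infinite perfect field of characteristic $p>P(6d+5)$.
\begin{enumerate}
\item Every smooth variety $U$ of dimension $d$ over $k$ is the complement of a simple normal crossings divisor in a smooth proper variety. The latter can be taken projective if $U$ is quasi-projective.
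\item Let $V\supset k$ be a valuation ring of an algebraic function field $K$ of transcendence degree $d$ over $k$. Then $V$ is the directed union of the algebraic regular local rings with quotient field $K$ which it dominates. Any finitely many nonzero elements of $V$ are units times monomials in a regular system of parameters of one of these rings.
\end{enumerate}
\end{Corollary}

\begin{proof}
For (1), choose a compactification of $U$, by Nagata's theorem or by taking a projective closure. Resolve it by Theorem \ref{I1}, which does not change $U$. Then apply Theorem \ref{I2}(1) to the ideal of the complement of $U$.

For (2), choose an affine model of $K$ whose coordinate ring lies in $V$ and contains the given elements. Resolve it, principalize the product of the elements, and take the local ring at the center of $V$. The union is directed because each of the rings in question is a localization of a finitely generated subalgebra of $V$.
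\end{proof}

\end{document}
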